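\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Hbar}{\overline{H}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Heights and the Kodaira dimension of Hurwitz spaces]
{Heights of ramification points and the Kodaira dimension of ordered Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hurwitz space of simple covers of $\PP^1$ of degree $k\geq 3$ and genus $g\geq 2$, with ordered branch points, is of general type for all but finitely many pairs $(g,k)$. More precisely, this holds whenever $g\geq 16$ or $k\geq 50$. The proof combines slope inequalities for fibered surfaces, the positivity of the N\'eron--Tate heights of the ramification points, and a study of the Dehn twists preserving a cover.
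\end{abstract}

\maketitle

\section*{Introduction}

Since Riemann, Clebsch and Hurwitz, algebraic curves have been studied by presenting them as branched covers of the line. Fix a genus $g$ and a degree $k$, and set $b=2g+2k-2$. The Hurwitz space $H^k_g$ parametrizes, up to isomorphism, the simply branched covers $f:C\to\PP^1$ of degree $k$ by a smooth connected complex curve of genus $g$, together with an ordering $p_1,\ldots,p_b$ of the branch points. It is a finite \'etale cover of $M_{0,b}$ and it maps to $M_g$. Harris and Mumford \cite{HM82} compactified it by admissible covers in their work on the Kodaira dimension of $\Mbar_g$.

If the ordering is forgotten, many of these spaces are covered by rational curves. The quotient $H^k_g/S_b$ is unirational for $k\leq 5$ and uniruled for $k\geq g+2$. For further unirational cases see Geiss \cite{G12} and Schreyer--Tanturri \cite{ST18}, and for results in the opposite direction see Farkas \cite{F18}.

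With the ordering the situation is quite different. Farkas and Mullane \cite{FM22} proved that the canonical class of the \textit{stack} of admissible covers is big for $g\geq 2$ and $k\geq 3$, and they also treated the canonical class of the coarse space of trigonal covers. This does not determine the birational type of $H^k_g$. Admissible covers have automorphisms along whole boundary divisors and along many deeper strata, so a pluricanonical form on the stack may have poles on a smooth model of the coarse space. Their work thus leads to the following problem.

\begin{question}\label{q:main}
Let $g\geq 2$ and $k\geq 3$. Is the variety $H^k_g$ of general type?
\end{question}

For $2k\geq g+2$ there is a generically finite dominant map $H^k_g\to M_{g,2k-g-2}$. As noted in \cite{FM22}, this answers the question when the target is of general type. That argument says nothing about covers of small degree, and it never applies for $g=2,3$.

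Our main result answers Question~\ref{q:main} outside an explicit finite set.

\begin{theorem}\label{thm:main}
Let $g\geq 2$ and $k\geq 3$. Assume one of the following conditions:
\begin{enumerate}
\item $g\geq 16$.
\item $k\geq 50$.
\end{enumerate}
Then every smooth projective model of $H^k_g$ is of general type.
\end{theorem}

We do not settle the pairs with both $g\leq 15$ and $k\leq 49$. The bound $16$ comes from a slope inequality of Lu--Zuo \cite{LZ18}, and the bound $50$ has not been optimized.

A general cover of degree three, four or five can be written down with free parameters. The theorem shows that this is no longer possible if one wants to write down its ramification points as well.

\begin{corollary}\label{cor:main}
Let $(g,k)$ be as in Theorem~\ref{thm:main}. Consider a family of simply branched covers of degree $k$ and genus $g$ over an irreducible curve of geometric genus at most one, which contains a very general cover. If all the ramification points are given by sections, then all the covers in the family are isomorphic.
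\end{corollary}

\subsection*{Strategy of the proof}
The log-canonical class of $\Mbar_{0,b}$ is $\psi-\partial$, where $\psi$ is the sum of the cotangent classes and $\partial$ is the boundary. So we look for pseudo-effective classes $\psi-\sum t(\Gamma)\Delta_\Gamma$ on the space of admissible covers, with boundary coefficients $t(\Gamma)$ as large as possible.

One such class is $8\lambda-\delta$. The idea of comparing the canonical class with divisors of slope at most eight on $\Mbar_g$ is due to Farkas--Mullane \cite{FM22}. However, this class gives $t(\Gamma)=0$ when a single sheet splits off the cover.

We obtain a second class from the N\'eron--Tate heights of the divisors $r_j-\frac1k f^*p_j$, where $r_j$ is the ramification point over $p_j$. Its boundary coefficients are energies of electrical flows on dual graphs, and they are large where the coefficients of the first class are small. A fixed convex combination of the two classes gives good bounds on every boundary divisor.

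Finally we pass to a resolution. The monodromy around a divisor at infinity is a product of Dehn twists preserving the cover. Our bounds suffice as soon as there are three twists in the product, and shorter products are handled by elementary arguments in $S_k$.

\section{Preliminary results}

We work over the complex numbers, with $g\geq 2$ and $k\geq 3$. All divisor classes have rational coefficients. In particular, we do not distinguish between classes on a stack and on its coarse space.

\subsection{Admissible covers}
Write $H=H^k_g$ and let $\Hbar$ be the normalization of $\Mbar_{0,b}$ in $H$. It is the coarse space of the smooth stack of twisted covers of \cite{ACV03}, so it is $\QQ$-factorial. The stack carries a universal admissible cover $f:\cC\to\cP$. We write $\pi$ for the projections to the base, $p_j$ for the branch sections, and $r_j$ for the ramification sections.

Let $\Gamma$ be an irreducible component of $\Hbar\setminus H$. It lies over the boundary divisor of $\Mbar_{0,b}$ given by a partition $I\sqcup J=\{1,\ldots,b\}$, with $|I|,|J|\geq 2$. We denote by $\Delta_\Gamma$ the part of the pull-back of that divisor which is supported on $\Gamma$, taken with its multiplicity.

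A general point of $\Gamma$ is a cover $C_\Gamma\to P_I\cup P_J$ of a union of two lines. Each component of $C_\Gamma$ is smooth and lies over one of the two lines; we say that it lies \textit{over $I$} or \textit{over $J$}. Each node $\nu$ joins a component over $I$ to a component over $J$, and has a ramification index $\mu_\nu$. These indices add up to $k$. On a disc transverse to $\Gamma$ in the stack, with parameter $z$, the node of the target has equation $xy=z^N$ and $\nu$ has equation $x'y'=z^{N/\mu_\nu}$. Here $N$ is the multiplicity of $\Delta_\Gamma$ on the disc. The same local description holds at all nodes of $\cC$, so $\cC$ has quotient singularities.

Suppose that a component $A$ has degree $m$, genus $h$, and $\ell$ nodes, and that it contains $n$ of the points $r_j$. The Riemann--Hurwitz formula reads
\begin{equation}\label{eq:RH}
\deg(\omega_{C_\Gamma}|_A)\ =\ 2h-2+\ell\ =\ n-m\ .
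\end{equation}
A \textit{sheet} is a component of degree one. A \textit{rational tail} is a connected subcurve of arithmetic genus zero which meets the rest of $C_\Gamma$ in one node. A node is \textit{essential} if it does not cut off a rational tail. We set $e_\nu=1$ if $\nu$ is essential and $e_\nu=0$ otherwise.

Some divisors with $|I|=2$ play a special role. We call $\Gamma$
\begin{itemize}
\item \textit{ordinary} if the components over $I$, other than sheets, are either two components of degree two, or one component of degree two with two essential nodes;
\item \textit{triple} if there is a component of degree three over $I$.
\end{itemize}

\subsection{Divisor classes}
We use the same notation for classes on $\Mbar_{0,b}$ or $\Mbar_g$ and for their pull-backs to $\Hbar$. Let $\psi=\sum\psi_j$ and $\partial=\sum\Delta_\Gamma$. The class
\[
\kappa\ =\ K_{\Mbar_{0,b}}+\partial\ =\ \psi-\partial
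\]
is ample on $\Mbar_{0,b}$, and
\begin{equation}\label{eq:psi}
\psi\ =\ \sum_\Gamma \psi(\Gamma)\Delta_\Gamma\ ,\qquad\text{where }\ \psi(\Gamma)=\frac{|I|\cdot|J|}{b-1}\ .
\end{equation}
See \cite{ACG11} for these standard facts. With $R=\sum r_j$ we have $\omega_\cC=f^*\omega_\cP+R$ for the relative dualizing sheaves. Moreover,
\begin{equation}\label{eq:products}
\pi_*(r_j^2)=-\frac{\psi_j}{2},\quad \pi_*(p_j^2)=-\psi_j,\quad \pi_*(p_j\cdot\omega_\cP)=\psi_j,\quad \pi_*(\omega_\cP^2)=-\partial\ .
\end{equation}
Hence $\pi_*(\omega_\cC^2)=\frac32\psi-k\partial$. Mumford's relation then gives the first of the formulas
\begin{equation}\label{eq:hodge}
8\lambda=\psi-\frac23\sum_\Gamma\sum_\nu\Big(\mu_\nu-\frac1{\mu_\nu}\Big)\Delta_\Gamma\ ,\qquad
\delta=\sum_\Gamma\sum_\nu\frac{e_\nu}{\mu_\nu}\Delta_\Gamma\ .
\end{equation}
It is due to Kokotov--Korotkin--Zograf \cite{KKZ11}; see also \cite{GK11}. In the second formula $\delta$ is the total boundary class of the stack of stable curves of genus $g$. It holds because stabilization discards the rational tails and adds up the thicknesses of the nodes along rational chains.

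\subsection{Slope inequalities}
By \cite{BDPP13}, applied on a resolution, a class on $\Hbar$ is pseudo-effective if it has non-negative degree on every irreducible curve through a very general point. After a finite base change such a curve carries a family of admissible covers with smooth general fiber. So we can use the following results.

\begin{theorem}[\textbf{Slope inequalities}]\label{thm:slope}
Let $S\to B$ be a relatively minimal fibration of genus $g\geq 2$ from a smooth projective surface onto a curve, which is not locally trivial. Let $\chi$ be the degree of its Hodge bundle.
\begin{enumerate}
\item \textup{(Xiao \cite{X87}, Cornalba--Harris \cite{CH88})} We have $\omega_{S/B}^2\geq(4-\frac4g)\chi$.
\item \textup{(Lu--Zuo \cite{LZ18})} If $g\geq 16$ and the general fiber is not hyperelliptic, then $\omega_{S/B}^2\geq 4\chi$.
\end{enumerate}
\end{theorem}

For a semistable family $\omega_{S/B}^2=(12\lambda-\delta)\cdot B$, and both $\lambda$ and $\delta$ have degree zero if the family is locally trivial. The image of $H$ in $M_g$ has dimension $\min\{3g-3,\,2g+2k-5\}$, see \cite{AC81}. So for $g\geq 3$ it is not contained in the hyperelliptic locus. We obtain:

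\begin{corollary}\label{cor:slope}
The class $(8g+4)\lambda-g\delta$ is pseudo-effective on $\Hbar$. If $g\geq 16$, so is $8\lambda-\delta$.
\end{corollary}

\section{Heights and pseudo-effective classes}

In this section we construct the pseudo-effective classes used in the proof. The description of local height corrections by electrical networks is classical, see for instance \cite{Z93}. We include a proof of the version we need.

\subsection{Energy on dual graphs}
Let $D$ be a divisor class on $\cC$ of degree zero on the fibers, and let $d_A$ be its degree on a component $A$ of $C_\Gamma$. A \textit{flow} for $D$ is a function $\varphi$ on the oriented edges of the dual graph of $C_\Gamma$, changing sign with the orientation, whose total outflow at each vertex $A$ is $d_A$. We define the \textit{energy}
\[
E_\Gamma(D)\ =\ \min_\varphi\ \sum_\nu\frac{\varphi_\nu^2}{\mu_\nu}\ .
\]
If $\nu$ is a separating node, then for every flow $|\varphi_\nu|$ is the absolute value of the degree of $D$ on either side of $\nu$.

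\begin{lemma}[\textbf{Positivity of heights}]\label{lem:height}
The class $-\pi_*(D^2)-\sum_\Gamma E_\Gamma(D)\Delta_\Gamma$ is pseudo-effective.
\end{lemma}

\begin{proof}
By the duality between flows and potentials,
\[
E_\Gamma(D)\ =\ \max_x\Big(2\sum_A x_Ad_A-\sum_\nu\mu_\nu(x_{A_\nu}-x_{A'_\nu})^2\Big)\ ,
\]
where $A_\nu$ and $A'_\nu$ are the components through $\nu$. There is a unique maximizer with $\sum x_A=0$. It is rational, and by uniqueness it is invariant under the monodromy of the components along $\Gamma$. So there is a vertical $\QQ$-divisor $V$ on $\cC$ which, along each $A$ and for each $\Gamma$, agrees with $x_A\cdot\pi^*\Delta_\Gamma$. It is $\QQ$-Cartier since $\cC$ has quotient singularities.

On a disc transverse to $\Gamma$ we have $V=N\sum x_AA$, and the node $\nu$ contributes $\mu_\nu/N$ to $A_\nu\cdot A'_\nu$. Therefore
\[
\pi_*\big((D+V)^2\big)\ =\ \pi_*(D^2)+\sum_\Gamma E_\Gamma(D)\Delta_\Gamma\ .
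\]
Now take any complete one-parameter family of admissible covers with smooth general fiber. The pull-back of $D+V$ to its total space has degree zero on the fibers. So its self-intersection is non-positive, by the Hodge index theorem. We conclude by \cite{BDPP13}.
\end{proof}

\subsection{Heights of the ramification points}
Consider the divisors $D_j=r_j-\frac1kf^*p_j$, and set
\[
E_j\ =\ E_\Gamma(D_j)\ ,\qquad G(\Gamma)\ =\ \sum_{j=1}^bE_j\ .
\]
By \eqref{eq:products} we have $\pi_*(D_j^2)=-(\frac12-\frac1k)\psi_j$. So Lemma~\ref{lem:height} yields:

\begin{proposition}\label{prop:G}
The class $(\frac12-\frac1k)\psi-\sum_\Gamma G(\Gamma)\Delta_\Gamma$ is pseudo-effective.
\end{proposition}

Let $j\in I$. Then $D_j$ has degree zero on the components over $J$. On a component $A$ of degree $m_A$ over $I$ it has degree $d_A=1-m_A/k$ if $r_j\in A$, and $d_A=-m_A/k$ otherwise. By the Cauchy--Schwarz inequality, the nodes of $A$ contribute at least $d_A^2/m_A$ to the energy. Summing over the components over $I$, we get
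\begin{equation}\label{eq:basic}
E_j\ \geq\ \frac1m-\frac1k\ ,\quad\text{if $r_j$ lies on a component of degree $m$.}
\end{equation}
Of course, the same holds for $j\in J$.

\subsection{Classes coming from slope inequalities}
We attach to each node the weight
\[
\theta_\nu\ =\ \frac23\Big(\mu_\nu-\frac1{\mu_\nu}\Big)+\frac{e_\nu}{\mu_\nu}\ ,
\]
and set $\Theta(\Gamma)=\sum_\nu\theta_\nu$. Then \eqref{eq:hodge} says that $8\lambda-\delta=\psi-\sum\Theta(\Gamma)\Delta_\Gamma$.

We call $\Gamma$ \textit{elliptic} if $|I|=3$ and the only component over $I$ which is not a sheet has degree two. This component then has genus one and a single node.

\begin{proposition}[\textbf{Large genus}]\label{prop:genus}
If $g\geq 16$, then
\[
\psi-\sum_\Gamma\Theta(\Gamma)\Delta_\Gamma-\frac32\sum_{\Gamma\textup{ elliptic}}\Delta_\Gamma
\]
is pseudo-effective.
\end{proposition}

\begin{proof}
We use the standard test curve of elliptic tails. An elliptic divisor $\Gamma$ is covered by complete curves $B$ along which only the four special points of $P_I$ move. The stable models consist of a varying elliptic tail attached to a fixed pointed curve of genus $g-1$. So
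\[
\lambda\cdot B>0\ ,\qquad \delta_0\cdot B=12\lambda\cdot B\ ,\qquad \delta_1\cdot B=-\lambda\cdot B\ ,
\]
and the other boundary classes have degree zero. The attaching node has index two, so $\delta_1=\frac12\Delta_\Gamma$ near $B$. Thus
\[
(8\lambda-\delta)\cdot B\ =\ \tfrac32\,\Delta_\Gamma\cdot B\ <\ 0\ .
\]
Let $M$ be ample and $\epsilon>0$ rational. By Corollary~\ref{cor:slope} the class $8\lambda-\delta+\epsilon M$ is represented by an effective divisor. Its components other than $\Gamma$ have non-negative degree on a general $B$. So it contains $(\frac32-O(\epsilon))\Delta_\Gamma$, for every elliptic $\Gamma$. Letting $\epsilon\to0$ gives the statement.
\end{proof}

In small genus only the first slope inequality is available. We make up for the loss with one more height.

\begin{proposition}[\textbf{Large degree}]\label{prop:degree}
Let $2\leq g\leq 15$ and $k\geq 50$. There is a pseudo-effective class $\psi-\sum\Theta'(\Gamma)\Delta_\Gamma$ such that $\Theta'(\Gamma)\geq 0.97\cdot\Theta(\Gamma)$ for all $\Gamma$, and $\Theta'(\Gamma)\geq 2$ if $\Gamma$ is ordinary.
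\end{proposition}

\begin{proof}
Set $\gamma=g-1$ and $\rho=1+\gamma/k$. The class
\[
D\ =\ \omega_\cC+\frac\gamma kf^*\omega_\cP\ =\ R+\rho f^*\omega_\cP
\]
has degree zero on the fibers. By \eqref{eq:products}, $\pi_*(D^2)=(2\rho-\frac12)\psi-\rho^2k\partial$. For each $\Gamma$ let $\varphi$ be the minimizing flow for $D$. Lemma~\ref{lem:height} shows that
\[
\Big(\frac12-2\rho\Big)\psi+\sum_\Gamma\sum_\nu\Big(\rho^2\mu_\nu-\frac{\varphi_\nu^2}{\mu_\nu}\Big)\Delta_\Gamma
\]
is pseudo-effective. Add $(8g+4)\lambda-g\delta$ and use \eqref{eq:hodge}. The coefficient of $\psi$ becomes $\gamma(k-2)/k$. Dividing by it, we get a pseudo-effective class $\psi-\sum\Theta'(\Gamma)\Delta_\Gamma$, where $\Theta'(\Gamma)=\sum_\nu\theta'_\nu$ and
\[
\theta'_\nu\ =\ \frac k{k-2}\Big(\theta_\nu-\frac{2\mu_\nu}k-\frac{\gamma\mu_\nu}{k^2}+\frac{\varphi_\nu^2+e_\nu-1}{\gamma\mu_\nu}\Big)\ .
\]

If $\nu$ is essential, then $\mu_\nu\leq\frac32\theta_\nu$. Hence
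\[
\theta'_\nu\ \geq\ \Big(1-\frac{1+3\gamma/(2k)}{k-2}\Big)\theta_\nu\ \geq\ \Big(1-\frac{1.42}{48}\Big)\theta_\nu\ \geq\ 0.97\cdot\theta_\nu\ .
\]
Otherwise $\nu$ cuts off a rational tail. On it $\omega_\cC$ has degree $-1$ and $f^*\omega_\cP$ has degree at most $-\mu_\nu$. So $|\varphi_\nu|\geq 1+\gamma\mu_\nu/k$, and
\[
\theta'_\nu\ \geq\ \frac k{k-2}\Big(\theta_\nu-\frac{2(\mu_\nu-1)}k\Big)\ \geq\ \frac{k-3}{k-2}\,\theta_\nu\ \geq\ 0.97\cdot\theta_\nu\ .
\]
For $\mu_\nu=2$ the first inequality here gives $\theta'_\nu\geq1$. This settles the ordinary divisors with two components of degree two over $I$.

For the other ordinary divisors, $D$ has degree $-2\gamma/k$ on the component of degree two over $I$. So the squares of the flows through its two nodes add up to at least $2\gamma^2/k^2$. Both nodes have $\mu_\nu=e_\nu=\theta_\nu=1$, so their weights $\theta'_\nu$ add up to at least $2$.
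\end{proof}

\section{Boundary coefficients}

Throughout this section $(g,k)$ is as in Theorem~\ref{thm:main}. We combine the classes of Section~2 with the weights
\[
\alpha\ =\ \frac43\Big(\frac12-\frac1k\Big)\ \geq\ \frac29\ ,\qquad \beta\ =\ 1-\alpha\ =\ \frac13+\frac4{3k}\ .
\]
So we have to bound from below the numbers
\[
t_0(\Gamma)\ =\ \frac43\,G(\Gamma)+\beta\,\Theta(\Gamma)\ .
\]
The best bound is needed for the divisors satisfying the following condition.
\begin{itemize}
\item[$(*)$] Every node of $C_\Gamma$ of index greater than one lies on a component of degree two.
\end{itemize}

\begin{proposition}[\textbf{Lower bounds on the boundary}]\label{prop:bounds}
\leavevmode
\begin{enumerate}
\item If $\Gamma$ is ordinary, then $\frac43G(\Gamma)\geq2\alpha$ and $\Theta(\Gamma)\geq2$.
\item If $\Gamma$ is triple, then $t_0(\Gamma)\geq\frac{112}{81}$.
\item If $\Gamma$ is elliptic, then $t_0(\Gamma)\geq3\alpha+\frac32\beta$.
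\item In all other cases $t_0(\Gamma)\geq\frac{14}9$. If moreover $(*)$ holds, then $t_0(\Gamma)\geq\frac{31}{15}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop $\Gamma$ from the notation. Let $A$ be a component over $I$, with invariants $m,h,\ell,n$ as in \eqref{eq:RH}, and let $\theta(A)$ be the sum of the weights of its nodes. By \eqref{eq:basic},
\begin{equation}\label{eq:u}
t_0\ \geq\sum_{A\text{ over }I}u(A)\ ,\qquad\text{where }\ u(A)=\frac{4n}3\Big(\frac1m-\frac1k\Big)+\beta\,\theta(A)\ .
\end{equation}
Statements (1) and (3) follow directly from \eqref{eq:basic} and the definition of the weights. For a triple divisor we have $m=3$, $n=2$ and $\theta(A)=\frac{16}9$. So $t_0\geq\frac{40}{27}-\frac8{27k}$, which gives (2). We prove (4) in three steps.

\medskip
\textbf{Step 1:} Suppose that a node $\nu$ of index one cuts off a rational tail $T$ which is not a single sheet. Then $t_0\geq\frac{32}{15}$.

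Say the component of $T$ through $\nu$ lies over $I$. Then $T$ has degree $x+1$ over $I$ and degree $x$ over $J$, where $x\geq1$ is the sum of the indices of its internal nodes. Summing \eqref{eq:RH} over $T$ shows that it contains $2x$ of the points $r_j$. The rest of the curve has positive genus, so $y=k-x\geq2$.

Assume $x\geq2$. The flow of $D_j$ through $\nu$ has absolute value at least $(y-1)/k$ if $r_j\in T$, and at least $x/k$ otherwise. Since $b-2x\geq2y+2$ and $xy\geq2(k-2)$, we get
\begin{align*}
k^2G\ &\geq\ 2x(y-1)^2+(2y+2)x^2\\
&=\ 2xy(k-2)+2x(x+1)\ \geq\ 4(k-2)^2+12\ .
\end{align*}
As $k\geq4$ here, this gives $G\geq\frac74$.

Assume $x=1$. Then $T$ consists of a component of degree two over $I$ and a sheet over $J$. For the two points $r_j\in T$, the node $\nu$ contributes $(k-2)^2/k^2$ to $E_j$. The nodes of the other components over $I$ contribute at least $(k-2)/k^2$. For any other $j\in I$ the flow through $\nu$ is $2/k$. For $j\in J$ the flow through each of the two nodes on $T$ is $1/k$. Hence
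\[
G\ \geq\ \frac{2(k-1)(k-2)+2(b-2)}{k^2}\ =\ 2-\frac2k+\frac{4(g-1)}{k^2}\ \geq\ \frac85\ ,
\]
where for $k\leq4$ we use $g\geq16$. In both cases $t_0\geq\frac43G\geq\frac{32}{15}$.

\medskip
From now on we assume that there is no tail as in Step 1. Call a node \textit{inner} if it does not lie on a sheet. Then the inner nodes of index one are essential. So
\begin{equation}\label{eq:inner}
\theta_\nu\ \geq\ \max\{1,\ \mu_\nu/2\}\qquad\text{for every inner node $\nu$.}
\end{equation}
Let $w$ be the sum of the indices of the inner nodes. Let $s$ be the number of sheets over $J$ and $s'$ the number of sheets over $I$. Then $k=w+s+s'$. Removing the sheets leaves a connected curve with components on both sides. So every component which is not a sheet has an inner node.

\medskip
\textbf{Step 2:} Statement (4) holds if $s,s'\geq1$.

Let $A$ be a component over $I$ which is not a sheet. Suppose it meets $s_A$ sheets and has $\ell_A$ inner nodes, of total index $w_A$. By \eqref{eq:RH},
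\[
n-2s_A\ =\ 2h-2+\ell_A+w_A\ \geq\ w_A/2\ .
\]
The inequality is clear for $w_A\geq2$. For $w_A=1$ the inner node is essential, so $h\geq1$ and it holds again. Summing over $A$, and arguing in the same way over $J$, we get
\[
|I|\ \geq\ 2s+w/2\ ,\qquad |J|\ \geq\ 2s'+w/2\ .
\]

Let $j\in I$. Each sheet over $I$ receives the flow $1/k$, and the total flow across the inner nodes is $s'/k$. By Cauchy--Schwarz,
\[
E_j\ \geq\ \frac{s'}{k^2}+\frac{s'^2}{k^2w}\ =\ \frac{s'(w+s')}{k^2w}\ \geq\ \frac1{k^2}\ .
\]
For $j\in J$ the same holds with $s$ in place of $s'$. We have $b-(2s+2s'+w)\geq2g-2$ and
\[
\Big(2s+\frac w2\Big)s'(w+s')+\Big(2s'+\frac w2\Big)s(w+s)\ =\ ss'(2k+w)+\frac{wk(k-w)}2\ .
\]
Together with $ss'\geq k-w-1$, these give
\[
G\ \geq\ \frac{2(k-w-1)}{kw}+\frac{k-w}{2k}+\frac{2(g-1)}{k^2}\ .
\]
Since $\Theta\geq w/2$ by \eqref{eq:inner}, we deduce
\[
t_0\ \geq\ \Big[\frac23+\frac8{3w}+\frac w6-\frac8{3k}\Big(1+\frac1w\Big)\Big]+\frac{8(g-1)}{3k^2}+\frac13\Big(\Theta-\frac w2\Big)\ .
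\]
The square bracket is at least $2-4/k$. For $w\geq2$ this follows from $\frac8{3w}+\frac w6\geq\frac43$, and for $w=1$ it is immediate. Moreover $\frac4k-\frac{8(g-1)}{3k^2}\leq\frac1{10}$, both for $g\geq16$ and for $k\geq50$. Hence
\[
t_0\ \geq\ \frac{19}{10}+\frac13\Big(\Theta-\frac w2\Big)\ \geq\ \frac{19}{10}\ .
\]

Now assume $(*)$. Take a component over $I$ and a component over $J$, each meeting a sheet, and join them by a shortest path in the dual graph. Its edges are inner nodes, and each of its vertices has at least two nodes. By $(*)$, a node of index greater than one lies on a component with no other node. So the path contains an inner node of index one. Then $\Theta\geq\frac{w+1}2$ and $t_0\geq\frac{19}{10}+\frac16=\frac{31}{15}$.

\medskip
\textbf{Step 3:} Statement (4) holds if $ss'=0$.

Exchanging the sides, we can assume $s=0$. If also $s'=0$, we choose the sides so that $|I|\leq|J|$. Then all components over $J$ have degree at least two. If $A$ lies over $I$ and is not a sheet, all its nodes are inner. So $\theta(A)\geq\max\{\ell,m/2\}$, while $n\geq m-2+\ell$ by \eqref{eq:RH}.

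Our lower bounds for $u(A)$ are affine functions of $1/k\in[0,1/m]$. So it suffices to check them at the endpoints $k=\infty$ and $k=m$.

For $m=2$ we have $u(A)=n\alpha+\beta\theta(A)$. This is at least $1$, and at least $1+\alpha>\frac76$ if $n\geq2$. For $m\geq3$ the two endpoints give $\frac43(1-\frac1m)+\frac m6$ and $\frac{m+4}6$, so $u(A)\geq\frac76$. Therefore, if at least two components over $I$ are not sheets, then either $\Gamma$ is ordinary or $t_0\geq\frac{13}6$.

It remains to treat the case of a single such component $A$. Then $n=|I|\geq2$.

\smallskip
\textbf{Case 3.1:} $m=2$.

If $n$ is even, then $A$ has two essential nodes of index one. As $\Gamma$ is not ordinary, $n\geq4$ and $u(A)\geq2+2\alpha\geq\frac{22}9$.

If $n=2h+1$, then $A$ has a single node, and $h\geq2$ because $\Gamma$ is not elliptic. When the node is essential, $u(A)\geq5\alpha+\frac32\beta\geq\frac{41}{18}$. Otherwise $h=g$, and $u(A)=1+2g\alpha>3$ by our assumptions on $(g,k)$.

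\smallskip
\textbf{Case 3.2:} $m\geq3$ and $\ell=1$.

The node of $A$ has index $m$, so $(*)$ fails and we only need $t_0\geq\frac{14}9$. If $m\geq4$, then $\theta(A)\geq\frac{5m}8$, and the two endpoints give at least $\frac{11}6$ and $\frac53$.

If $m=3$, then $h\geq1$ and $n\geq4$, because $\Gamma$ is not triple. For $k\geq4$ we get $u(A)\geq\frac{64}{27}-\frac{80}{27k}\geq\frac{44}{27}$. For $k=3$ there are no sheets, so $|I|\leq|J|$. Then both components have positive genus, the node is essential, and $u(A)=\frac79\cdot\frac{19}9>\frac{14}9$.

\smallskip
\textbf{Case 3.3:} $m\geq3$, $\ell\geq2$, and there is only one component over $J$.

No node of $A$ is separating. So $\theta(A)\geq\frac{2m}3$ and $n\geq m$. The two endpoints give at least $2$ and $\frac{2(m+4)}9\geq\frac{14}9$. There is no component of degree two, so under $(*)$ all the indices are one. Then $\theta(A)=m$, and both endpoints give at least $\frac73$.

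\smallskip
\textbf{Case 3.4:} $m\geq3$, $\ell\geq2$, and there are several components over $J$.

One of them has degree $m'\in[2,k/2]$, and in particular $k\geq4$. By \eqref{eq:basic} its ramification points contribute to $t_0$ at least
\[
\frac43(m'-1)\Big(\frac1{m'}-\frac1k\Big)\ \geq\ \alpha\ ,
\]
since the left side is concave in $m'$ and equals $\alpha$ at both ends of the interval. Using $n\geq m$ and $\theta(A)\geq\max\{2,m/2\}$, we get
\[
t_0\ \geq\ u(A)+\alpha\ \geq\ 2+\frac{\max\{2,m/2\}}3-\frac{2m+4}{3k}\ .
\]
For $k\geq7$ the right side is at least $\frac{44}{21}>\frac{31}{15}$.

For $4\leq k\leq6$ we have $g\geq16$ and $b\geq38$. If $m<k$, then \eqref{eq:basic} gives $E_j\geq\frac1{30}$ for all $j$. If $m=k$, there are no sheets, so $|J|\geq19$. The components over $J$ have degree at most $k-2$, so $E_j\geq\frac1{12}$ for $j\in J$. In both cases $G\geq\frac{19}{15}$, and $t_0\geq\frac43\cdot\frac{19}{15}+2\beta\geq\frac{14}5$.
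\end{proof}

Putting this together with Section~2, we obtain the class that we were looking for.

\begin{corollary}\label{cor:class}
There is a pseudo-effective class $\psi-\sum t(\Gamma)\Delta_\Gamma$ on $\Hbar$ such that:
\begin{enumerate}
\item $t(\Gamma)\geq2$ if $\Gamma$ is ordinary.
\item $t(\Gamma)>2$ if $\Gamma$ satisfies $(*)$ and is not ordinary.
\item $t(\Gamma)>\frac32$ if $\Gamma$ is not triple, and $t(\Gamma)>\frac43$ if it is.
\end{enumerate}
\end{corollary}

\begin{proof}
For $g\geq16$ add $\frac43$ times the class in Proposition~\ref{prop:G} to $\beta$ times the class in Proposition~\ref{prop:genus}. Then $t(\Gamma)=t_0(\Gamma)+\frac32\beta\geq3$ for elliptic $\Gamma$, and $t(\Gamma)=t_0(\Gamma)$ otherwise. Triple divisors do not satisfy $(*)$, so Proposition~\ref{prop:bounds} gives the statement.

For $g\leq15$ and $k\geq50$ use Proposition~\ref{prop:degree} in place of Proposition~\ref{prop:genus}. Then $t(\Gamma)\geq2$ for ordinary $\Gamma$, and $t(\Gamma)\geq0.97\cdot t_0(\Gamma)$ for all $\Gamma$. Here $\alpha\geq\frac{16}{25}$, so $t_0(\Gamma)\geq\frac{31}{15}$ also for elliptic $\Gamma$. It remains to note that
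\[
0.97\cdot\frac{31}{15}>2\ ,\qquad 0.97\cdot\frac{14}9>\frac32\ ,\qquad 0.97\cdot\frac{112}{81}>\frac43\ .\qedhere
\]
\end{proof}

\section{Dehn twists preserving a cover}

A point of $H$ is given by a pointed sphere and a monodromy representation to $S_k$, up to conjugation. Let $c$ be a simple closed curve on the sphere which splits the branch points as $I\sqcup J$, with $|I|,|J|\geq2$. Pinching $c$ leads to a boundary divisor $\Gamma_c$, which can be read off from the monodromy as follows.

Let $G_I$ and $G_J$ be the monodromy groups of the two discs bounded by $c$. They are generated by transpositions, so each is the product of the symmetric groups of its orbits. These orbits correspond to the components of $C_{\Gamma_c}$. The nodes correspond to the cycles of the monodromy $\sigma\in G_I\cap G_J$ along $c$. The Dehn twist $T_c$ conjugates the monodromies of the points in $I$ by $\sigma$ and leaves the others unchanged. The arguments below do not depend on the sign convention for twists.

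We will use repeatedly that a permutation centralizing $G_I$ fixes every letter in an orbit of $G_I$ of size at least three.

\begin{lemma}[\textbf{Short products of twists}]\label{lem:twists}
\leavevmode
\begin{enumerate}
\item If $T_c$ preserves the cover, then $\Gamma_c$ satisfies $(*)$.
\item Suppose that $\Gamma_c$ is triple. Then $T_c^2$ does not preserve the cover. Neither does $T_cT_{c'}$, for any curve $c'$ as above which is disjoint from $c$ and not isotopic to it.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $T_c^a$ changes the monodromy by conjugation with $\xi\in S_k$. Then $\xi$ centralizes $G_J$ and $\sigma^{-a}\xi$ centralizes $G_I$. So $\sigma^a$ fixes every letter whose orbits under $G_I$ and $G_J$ both have size at least three. For $a=1$ this is statement (1). For $a=2$ it shows that $\sigma$ has no cycle of length three, which is the first part of (2).

For the second part, let $|I|=2$. The curves $c$ and $c'$ bound disjoint discs, containing sets $I$ and $I'$ of branch points, and the rest of the sphere is an annulus. Take the base point in the annulus. Let $\sigma$ and $\sigma'$ be the monodromies along the positively oriented boundaries of the two discs. Then $\sigma\sigma'$ is a product of monodromies of branch points in the annulus. The map $T_cT_{c'}$ conjugates the monodromies of $I$ by $\sigma$, those of $I'$ by $\sigma'$, and fixes those in the annulus.

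Suppose that this is conjugation with $\xi$. Let $\Lambda$ be the support of the three-cycle $\sigma$. Since $G_I$ is the symmetric group of $\Lambda$, we have $\xi=\sigma$ on $\Lambda$. A transposition commuting with $\xi$ therefore fixes $\Lambda$ pointwise. So $\sigma\sigma'$ does too, that is, $\sigma'=\sigma^{-1}$ on $\Lambda$. In particular $\Lambda$ lies in one orbit of $G_{I'}$. As $\sigma'^{-1}\xi$ centralizes $G_{I'}$, we get $\xi=\sigma^{-1}$ on $\Lambda$. This is a contradiction.
\end{proof}

\section{Proofs of the main results}

\subsection{The canonical class of a resolution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X\to\Hbar$ be a projective resolution which is an isomorphism over $H$, and such that $X\setminus H=\bigcup F$ is a simple normal crossings divisor. Let $\phi:X\to\Mbar_{0,b}$ be the induced generically finite morphism. Logarithmic forms pull back to logarithmic forms, so
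\begin{equation}\label{eq:log}
K_X+\sum F-\phi^*\kappa\quad\text{is effective.}
\end{equation}

\textbf{Step 1:} We split off from $\kappa$ a boundary divisor with large coefficients.

Let $P=\psi-\sum t(\Gamma)\Delta_\Gamma$ be the class in Corollary~\ref{cor:class}. Choose rational numbers $0<\eta\ll\epsilon\ll1$. By \eqref{eq:psi} we can write
\begin{equation}\label{eq:split}
(1-\eta)\kappa\ =\ (1+\epsilon)P+\sum_\Gamma a(\Gamma)\Delta_\Gamma\ ,
\end{equation}
where
\[
a(\Gamma)\ =\ t(\Gamma)-1+\epsilon\big(t(\Gamma)-\psi(\Gamma)\big)-\eta\big(\psi(\Gamma)-1\big)\ .
\]
For an ordinary divisor $\psi(\Gamma)<2\leq t(\Gamma)$, so $a(\Gamma)>1$. The other inequalities in Corollary~\ref{cor:class} are strict, so they survive the perturbation. Hence:
\begin{itemize}
\item $a(\Gamma)>\frac13$ for every $\Gamma$;
\item $a(\Gamma)>\frac12$ if $\Gamma$ is not triple;
\item $a(\Gamma)>1$ if $\Gamma$ satisfies $(*)$.
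\end{itemize}

\textbf{Step 2:} The pull-back of $\sum a(\Gamma)\Delta_\Gamma$ to $X$ contains every $F$ with multiplicity greater than one.

Take a small disc transverse to $F$ at a general point. Its center maps to a singular stable curve in $\Mbar_{0,b}$. The nodes of this curve correspond to disjoint vanishing cycles $c$ on a nearby pointed sphere. Let $\tau_c\geq1$ be the order of vanishing, on the disc, of the smoothing parameter of the node $c$. The multiplicity in question is
\[
\sum_c\tau_c\cdot a(\Gamma_c)\ .
\]
The monodromy of the pointed sphere along the boundary of the disc is $\prod T_c^{\tau_c}$. This boundary is a closed loop in $H$, so the product preserves the cover.

If $\sum\tau_c\geq3$, the bound $a(\Gamma_c)>\frac13$ suffices. If $\sum\tau_c=2$, then no $\Gamma_c$ is triple by Lemma~\ref{lem:twists}(2), so $a(\Gamma_c)>\frac12$. If $\sum\tau_c=1$, then $\Gamma_c$ satisfies $(*)$ by Lemma~\ref{lem:twists}(1), so $a(\Gamma_c)>1$. This proves the claim of Step 2.

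\smallskip
By \eqref{eq:split} and Step 2, the class $(1-\eta)\phi^*\kappa-\sum F$ is pseudo-effective. By \eqref{eq:log}, so is $K_X-\eta\,\phi^*\kappa$. Since $\kappa$ is ample and $\phi$ is generically finite, $K_X$ is big.
\end{proof}

\subsection{Families with marked ramification points}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The sections order the branch points, so the family defines a morphism from its base to $H$. By Theorem~\ref{thm:main}, the curves of geometric genus at most one in $H$ lie in a countable union of proper closed subsets. A very general cover avoids the image of this union in $H/S_b$. So the morphism is constant.
\end{proof}

\end{document}
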